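\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bd}{\mathbf d}
\newcommand{\bc}{\mathbf c}
\newcommand{\oR}{\overline R}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\PP}{\mathrm P}
\newcommand{\QQ}{\mathrm Q}

\title{Fr\"oberg's Conjecture in Four Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\"oberg conjectured in 1985 a formula for the Hilbert series of the
quotient of a polynomial ring by general forms, and Anick proved it in
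three variables in 1986. We prove it in four variables, for any number of
forms of arbitrary degrees $d_1\le\cdots\le d_r$, over every infinite
field. In degrees at most $d_1+d_2-3$ the proof combines a dimension count
for catalecticant loci with the Brunn--Minkowski inequality. In the
remaining degrees we let all generators but the first two acquire a common
linear factor. This turns the conjecture into a rank problem on $d_1d_2$
points of a plane. We solve that problem by uniform position and by an
induction in which one generator keeps its linear factor. As a
consequence, Artinian quotients by general forms in four variables have
the maximal rank property in every characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fr\"oberg's conjecture says that general forms behave like a regular
sequence until they generate all forms of some degree. In $n$ variables it
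is known for $n=2$~\cite{Froberg} and $n=3$~\cite{Anick}, and in
characteristic zero for at most $n+1$ forms~\cite{Stanley,Watanabe}. In
four variables the first case left by these theorems is that of six forms.
Wang~\cite{Wang} recently settled six forms of equal degree $d\le30$ by
computer, and for large $d$ he determined their Hilbert function outside
an interval of about $13d/160$ degrees.

This paper proves the conjecture in four variables, with no restriction on
the number of forms, their degrees, or the characteristic.

\subsection*{Conventions}
The field $k$ is infinite and $S=k[x_1,x_2,x_3,x_4]$. A \emph{type} is a
finite list $\bd=(d_1,\ldots,d_r)$ of positive integers. The word
\emph{general} refers to a nonempty Zariski-open set of coefficients, and
$A(\bd)$ denotes the quotient of $S$ by general forms of degrees
$d_1,\ldots,d_r$. Define integers $F_\bd(q)$ by
\[
 \sum_{q\ge0}F_\bd(q)\,t^q=\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^4}.
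\]
The \emph{predicted dimension} in degree $q$ is $F_\bd(q)$ if
$F_\bd(0),\ldots,F_\bd(q)$ are all positive, and zero otherwise. The
corresponding truncation of a power series is written $[\;\cdot\;]_+$.

\subsection{The main theorem}

\begin{maintheorem}\label{thm:main}
Let $k$ be an infinite field. For all $r$ and all positive integers
$d_1,\ldots,d_r$, the quotient of $k[x_1,x_2,x_3,x_4]$ by general forms of
degrees $d_1,\ldots,d_r$ has Hilbert series
\[
 \left[\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^4}\right]_+ .
\]
\end{maintheorem}

Linear forms are allowed, and the proof does not use the known cases. So
it also gives a new proof of Anick's theorem.

The proof is by induction on the degree $q$. The main point is to show
that the forms generate $S_q$ when this is predicted. Order the degrees
increasingly. For $q\le d_1+d_2-3$ we study the variety swept out by the
functionals on $S_q$ that annihilate the ideal. If the forms had both a
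relation and a nonzero quotient in degree $q$, the conormal space of this
variety would be small. But it contains a product of two spaces of forms,
and the Brunn--Minkowski inequality shows that the product is too large.

For $q\ge d_1+d_2-2$ we keep $f_1,f_2$ general, write $x=x_4$, and put
\begin{equation}\label{eq:degeneration}
 f_m=xg_m+\varepsilon p_m\qquad(3\le m\le r).
\end{equation}
At $\varepsilon=0$ all generators vanish on the set $Z$ of $d_1d_2$ points
where $f_1=f_2=x=0$. By induction, the quotient in degree $q$ is then the
space $k^Z$ of functions on $Z$. Let $W$ be the space of restrictions to
$Z$ of the relations of degree $q-1$ among the $g_m$ modulo $(f_1,f_2)$.
The deformation removes the quotient provided that
\begin{equation}\label{eq:firstorder}
 W\longrightarrow k^Z,\qquad w\longmapsto\sum_m p_mw_m
\end{equation}
is surjective. Each $p_m$ can be prescribed on more than half of $Z$.
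Together with uniform position, this reduces the surjectivity
of~\eqref{eq:firstorder} to a lower bound for the projection of $W$ to a
\emph{single} coordinate $w_i$.

\subsection{One linear factor}
That projection measures the change in the ideal when $g_i$ is replaced by
$xg_i$. We therefore prove the following statement along with
Theorem~\ref{thm:main}.

\begin{maintheorem}\label{thm:factor}
Let $2\le d_1\le\cdots\le d_r$ and $3\le j\le r$. Let $f_j=xg_j$ with
$g_j$ general of degree $d_j-1$, and let $f_m$ be general of degree $d_m$
for $m\ne j$. Then $S/(f_1,\ldots,f_r)$ has the predicted dimension in
every degree $q\ge d_1+d_2-2$.
\end{maintheorem}

On $Z$, any one coordinate of a relation is determined by the others. We
can thus afford to take $p_j=0$ in~\eqref{eq:degeneration}. The factor $x$
of $f_j$ is then the same as the one used in the degeneration, and linear
factors do not accumulate as the induction proceeds.

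\subsection{Further results}
Multiplication by a general form of any degree has maximal rank on every
$A(\bd)$. In particular, the Artinian ones have the weak Lefschetz property
in all characteristics (Corollary~\ref{cor:lefschetz}). In five variables
we obtain the conjectured Hilbert function up to and including its peak
(Corollary~\ref{cor:more}). The full conjecture in five or more variables
remains open. No proof in this paper relies on a computer calculation.

\subsection{Related work}
For forms of equal degree $d$, the conjecture holds in degree $d+1$ by
Hochster and Laksov~\cite{HL}, and in degree $d+2$ for $d>2$ by Boij,
Dannetun and Lundqvist~\cite{BDL}. Other numerical ranges are treated
in~\cite{Aubry,MM,Nenashev,BC}. In four variables, the computations
of~\cite{Nicklasson,Wang} complete the case of equal degrees $d\le9$.
See~\cite{FLOS} for a survey.

Several of our tools have well-known sources. Counting dimensions on an
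incidence variety goes back to~\cite{HL} and is also the method
of~\cite{Aubry,BDL}. Those papers parametrize relations, whereas we
parametrize functionals and use the tangent spaces of catalecticant loci,
as in Iarrobino and Kanev~\cite{IK}. Applying the Brunn--Minkowski
inequality to initial monomials is an idea of Okounkov~\cite{Okounkov},
developed by Kaveh and Khovanskii~\cite{KK}. Specializing along a
hyperplane and keeping a first-order term is in the spirit of the Horace
method~\cite{Hirschowitz,AH}. Uniform position and its proof by monodromy
are due to Harris~\cite{Harris}. A different link between Fr\"oberg's
conjecture and forms with finitely many common zeros appears
in~\cite{GKT}.

\subsection{Organization}
Section~\ref{sec:setup} sets up the induction, and Section~\ref{sec:low}
treats the degrees $q\le d_1+d_2-3$. Section~\ref{sec:points} gives
criteria for the surjectivity of~\eqref{eq:firstorder}, and
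Section~\ref{sec:koszul} bounds the number of Koszul relations on $Z$.
Section~\ref{sec:step} carries out the degeneration. The theorems and
their corollaries are deduced in Section~\ref{sec:proof}, and
Section~\ref{sec:open} lists open problems.

\section{The inductive statements}\label{sec:setup}

Our assertions concern generic ranks of matrices whose entries are integer
polynomials in the coefficients. We may therefore assume that $k$ is
algebraically closed. We may also treat one degree at a time: for $r\le3$
general forms are a regular sequence, and for $r\ge4$ their quotient has
finite length. Put $N(n)=\binom{n+3}3$ and $N'(n)=\binom{n+2}2$ for
$n\ge0$. These and all other Hilbert functions are zero for $n<0$.

Consider the following statements.
\begin{itemize}
\item[$\PP(q)$:] For every type $\bd$, the algebra $A(\bd)$ has the
predicted dimension in all degrees at most $q$.
\item[$\QQ(q)$:] For every type with $2\le d_1\le\cdots\le d_r$ and
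$d_1+d_2-2\le q$, and every $j\ge3$, the quotient in
Theorem~\ref{thm:factor} has the predicted dimension in degree $q$.
\end{itemize}
Both are trivial for $q=0$.

\begin{lemma}\label{lem:consequences}
Assume $\PP(p)$, and let $B=A(\bd)$.
\begin{enumerate}
\item[(a)] If $B_p\ne0$, then $\dim B_n=F_\bd(n)>0$ for $0\le n\le p$.
\item[(b)] Multiplication by a general form of any positive degree $c$ has
maximal rank from $B_{n-c}$ to $B_n$ for $n\le p$. The sequence
$\dim B_0,\ldots,\dim B_p$ increases strictly up to some index and is
nonincreasing from there on.
\item[(c)] If $B_p\ne0$, then any five entries of $\bd$ have sum at least
$2p+5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) restates $\PP(p)$. If the map in (b) is not surjective, apply (a)
in degree $n$ to $\bd$ and to $(\bd,c)$. The cokernel has dimension
$\dim B_n-\dim B_{n-c}$, so the map is injective. A linear form that is
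surjective onto $B_n$ is surjective in all higher degrees, which gives the
second assertion of (b).

For (c), let $\bc$ consist of the five entries, and put $s=\sum c_i-4$.
Then $A(\bc)_p\ne0$, so $F_\bc$ is positive on $[0,p]$. Its generating
series is the polynomial $(1-t)\prod_i(1+t+\cdots+t^{c_i-1})$ of degree
$s$, and $F_\bc(s-p)=-F_\bc(p)<0$. Hence $s-p>p$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $\varphi,\psi\colon V\to V'$ be linear maps of finite-dimensional
spaces with $\varphi(V)+\psi(\ker\varphi)=V'$. Then
$\varphi+\varepsilon\psi$ is surjective for general $\varepsilon\in k$.
\end{lemma}

\begin{proof}
Write $V=V_0\oplus\ker\varphi$. The map that equals
$\varphi+\varepsilon\psi$ on $V_0$ and $\psi$ on $\ker\varphi$ is
surjective at $\varepsilon=0$. For $\varepsilon\ne0$ it has the same image
as $\varphi+\varepsilon\psi$.
\end{proof}

The \emph{density} of a space of forms of degree $n$ is its dimension
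divided by the number of monomials of degree $n$. The next fact is
classical.

\begin{lemma}\label{lem:density}
If $J$ is a homogeneous ideal of a polynomial ring, then the density of
$J_n$ is a nondecreasing function of $n\ge0$.
\end{lemma}

\begin{proof}
Pass to an initial ideal, and let $v$ be the number of variables. For a
monomial $u\in J_n$, give the pair $(u,x_i)$ a weight equal to the
exponent of $x_i$ in $x_iu$. The total weight is $(n+v)\dim J_n$. The pairs
with a given product have total weight at most $n+1$. Thus
$(n+1)\dim J_{n+1}\ge(n+v)\dim J_n$, which is the assertion.
\end{proof}

\section{Low degrees and the Brunn--Minkowski inequality}\label{sec:low}

For spaces of forms $U$ and $V$, write $UV$ for the span of the products.

\begin{lemma}\label{lem:BM}
Let $U\subseteq S_a$ and $V\subseteq S_b$ have densities
$0<\alpha\le\beta$, and let $m\ge3$. Then
\[
 \dim UVS_m\ge\alpha N(a+b+m)+(\beta-\alpha)N(b).
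\]
\end{lemma}

\begin{proof}
Replacing $U$ and $V$ by their initial spaces does not increase the left
side. For monomial spaces the inequality does not depend on the field, so
we may assume that the characteristic is zero. Take initial spaces once
more, after a general change of coordinates. Then $U$ and $V$ are strongly
stable~\cite[Section~15.9]{Eisenbud}: their sets of monomials are closed
under replacing a variable by one of smaller index. So is $UV$.

Set $x_4=1$, and let $\mathfrak a$ and $\mathfrak b$ be the ideals of
$k[x_1,x_2,x_3]$ generated by the images of $U$ and $V$. For a monomial
ideal $\mathfrak c$ of this ring, let $C_{\mathfrak c}(n)$ count its
monomials of degree at most $n$. In a monomial of $U$ or $UV$, each factor
$x_4$ may be replaced by any variable. It follows that
\begin{equation}\label{eq:counts}
 C_{\mathfrak a}(a)=\dim U,\qquad
 C_{\mathfrak{ab}}(a+b+n)=\dim UVS_n\quad(n\ge0).
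\end{equation}

For an integer $s\ge1$, put
\[
 X_s(\mathfrak c)=\bigl\{y\in\mathbb R_{\ge0}^3:\ y_1+y_2+y_3\le s,\
 x_1^{\lfloor y_1\rfloor}x_2^{\lfloor y_2\rfloor}x_3^{\lfloor y_3\rfloor}
 \in\mathfrak c\bigr\}.
\]
A monomial of degree $n$ contributes volume $1$, $5/6$ or $1/6$ according
as $n\le s-3$, $n=s-2$ or $n=s-1$. Therefore
\begin{equation}\label{eq:volume}
 6\vol X_s(\mathfrak c)
 =C_{\mathfrak c}(s-3)+4C_{\mathfrak c}(s-2)+C_{\mathfrak c}(s-1).
\end{equation}

Let $\theta$ be the density of $\mathfrak a_a$. By~\eqref{eq:counts},
$\alpha$ is a weighted average of the densities of
$\mathfrak a_0,\ldots,\mathfrak a_a$. Lemma~\ref{lem:density} gives
$\theta\ge\alpha$ and
$\dim\mathfrak a_{a+1}-\dim\mathfrak a_a\ge\theta(a+2)$. Hence
\[
 6\vol X_{a+2}(\mathfrak a)
 =6\dim U+\dim\mathfrak a_{a+1}-\dim\mathfrak a_a
 \ge\alpha\bigl(6N(a)+a+2\bigr)=\alpha(a+2)^3 .
\]
In the same way $6\vol X_{b+2}(\mathfrak b)\ge\beta(b+2)^3$.

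Put $s=a+b+4$, and let $\gamma$ be the density of $UVS_m$. Since $m\ge3$,
equation~\eqref{eq:counts} and Lemma~\ref{lem:density} give
$C_{\mathfrak{ab}}(n)\le\gamma N(n)$ for $s-3\le n\le s-1$. Comparing
\eqref{eq:volume} for $\mathfrak{ab}$ and for the unit ideal, we get
$6\vol X_s(\mathfrak{ab})\le\gamma s^3$. Moreover
$X_{a+2}(\mathfrak a)+X_{b+2}(\mathfrak b)\subseteq X_s(\mathfrak{ab})$.
The Brunn--Minkowski inequality
$\vol(X+Y)^{1/3}\ge\vol(X)^{1/3}+\vol(Y)^{1/3}$ holds for nonempty bounded
measurable sets in $\mathbb R^3$ with measurable sum~\cite{Gardner}. It
yields
\[
 \gamma s^3\ge\bigl(\alpha^{1/3}(a+2)+\beta^{1/3}(b+2)\bigr)^3
 \ge\alpha s^3+(\beta-\alpha)(b+2)^3 .
\]
Multiply by $N(a+b+m)/s^3$, which is at least $1/6$, and use
$(b+2)^3\ge6N(b)$.
\end{proof}

\begin{proposition}\label{prop:low}
Let $r\ge2$ and $d_1\le\cdots\le d_r\le q\le d_1+d_2-3$. Put $e_i=q-d_i$.
For general $f_i\in S_{d_i}$, the map
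$\bigoplus_iS_{e_i}\to S_q$, $(a_i)\mapsto\sum a_if_i$, has maximal rank.
\end{proposition}

\begin{proof}
Let $\Omega\subseteq\bigoplus_iS_{d_i}$ be the open set on which the rank
is largest and $f_1\ne0$. Suppose that on $\Omega$ the kernel has
dimension $z>0$ and the cokernel has dimension $c>0$. Then
$c-z=N(q)-\sum_iN(e_i)$.

The pairs $(f,\varphi)\in\Omega\times S_q^*$ in which $\varphi$ annihilates
$(f_1,\ldots,f_r)_q$ form a vector bundle of rank $c$ over $\Omega$. Let
$Y\subseteq S_q^*$ be the closure of its image, and let $\varphi$ be a
general point of this irreducible variety. Define an ideal $J$ by
\[
 J_n=\{a\in S_n:\varphi(aS_{q-n})=0\}.
\]
The spaces $J_{d_i}$ and $J_{e_i}$ are the two kernels of the bilinear form
$(a,b)\mapsto\varphi(ab)$ on $S_{d_i}\times S_{e_i}$, so they have the same
codimension. The fiber of the bundle's projection over $\varphi$ is the
nonempty open subset $\Omega\cap\bigoplus_iJ_{d_i}$ of
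$\bigoplus_iJ_{d_i}$. Consequently
\[
 \dim Y=c+\sum_i\bigl(N(e_i)-\dim J_{e_i}\bigr)
       =N(q)+z-\sum_i\dim J_{e_i}.
\]

At $\varphi$, each of these bilinear forms has its largest rank on $Y$. A
tangent vector to the variety of bilinear forms of rank at most $n$, at a
form of rank exactly $n$, vanishes on the product of the two kernels. Thus
the tangent space of $Y$ at $\varphi$ annihilates $J_{d_i}J_{e_i}$, and
\begin{equation}\label{eq:conormal}
 \dim J_{d_i}J_{e_i}\le\sum_{l=1}^r\dim J_{e_l}-z\qquad(1\le i\le r).
\end{equation}

Let $\alpha$ and $\beta$ be the densities of $J_{e_2}$ and $J_{e_1}$. By
Lemma~\ref{lem:density}, $\alpha\le\beta$, and $J_{e_l}$ has density at
most $\alpha$ for $l\ge2$. If $\alpha=0$, then~\eqref{eq:conormal} gives
$\dim f_1J_{e_1}\le\dim J_{e_1}-z$, which is absurd. So $\alpha>0$.

Put $m=d_2-e_1\ge3$. Then $J_{d_2}\supseteq J_{e_1}S_m$. By
Lemma~\ref{lem:BM} and~\eqref{eq:conormal} for $i=2$,
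\[
 \alpha N(q)+(\beta-\alpha)N(e_1)
 \le\beta N(e_1)+\alpha\sum_{l\ge2}N(e_l)-z .
\]
This says $\alpha c+(1-\alpha)z\le0$, a contradiction.
\end{proof}

\section{A rank problem on a plane section}\label{sec:points}

In this section and the next two, $f_1$ and $f_2$ are general forms of
degrees $d_1\le d_2$. Put
\[
 R=S/(f_1,f_2),\qquad\oR=R/xR,\qquad\nu=d_1d_2,\qquad\sigma=d_1+d_2-3 .
\]
The element $x$ is a nonzerodivisor on $R$, and $\oR$ is the homogeneous
coordinate ring of a set $Z$ of $\nu$ distinct points. After choosing
coordinate vectors for these points, we regard every $\oR_n$ as a subspace
of the ring $k^Z$. Write
\[
 h(n)=\dim\oR_n,\qquad\rho(n)=\dim R_n=\sum_{m\le n}h(m).
\]
The differences $h(n)-h(n-1)$ are the coefficients of
$(1+\cdots+t^{d_1-1})(1+\cdots+t^{d_2-1})$. They are positive, symmetric
and unimodal on $[0,\sigma+1]$. Hence $h$ increases strictly on
$[-1,\sigma+1]$, and
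\begin{equation}\label{eq:symmetry}
 h(n)+h(\sigma-n)=\nu\quad(n\in\mathbb Z),\qquad
 h(n)=N'(n)\quad(n<d_1).
\end{equation}
In particular $h(n)=\nu$ for $n>\sigma$. We shall also use
\begin{equation}\label{eq:rho}
 \rho(n)=\nu\Bigl(n-\frac{\sigma-1}2\Bigr)\quad(n\ge\sigma),\qquad
 2\rho(n)\le(n+2)h(n)\quad(0\le n\le\sigma).
\end{equation}
The equality follows by summing~\eqref{eq:symmetry}. For the inequality,
let $0\le m<n$. Then $h(n)-h(m)$ is a sum of $n-m$ consecutive differences,
so it is at least the sum $h(n-m-1)$ of the first $n-m$ of them. Summing
over $m$ gives $2\rho(n-1)\le nh(n)$.

\subsection{Uniform position}
Let $E$ be a finite set. We write elements of $k^{E\times Z}$ as tuples
$w=(w_m)_{m\in E}$ of functions on $Z$, and denote the projections to one
or two coordinates by $\pr_i$ and $\pr_{i,l}$. Call a subspace
$W\subseteq k^{E\times Z}$ \emph{uniform} if, for each
$T\subseteq E\times Z$, the dimension of the image of $W$ in $k^T$ is
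unchanged when $T$ is moved by a permutation of $Z$. Coordinate
projections of uniform spaces are uniform.

\begin{lemma}\label{lem:uniform}
Fix $n$, and let $f_1,f_2$ and $g_m$ $(m\in E)$ be general forms of given
degrees. Then $\oR_n\subseteq k^Z$ is uniform. So is the image in
$k^{E\times Z}$ of
\[
 \Syz_n(g)=\Bigl\{(a_m)\in\bigoplus_{m\in E}R_{n-\deg g_m}:
            \sum_m a_mg_m=0\Bigr\}.
\]
\end{lemma}

\begin{proof}
We may assume $d_2\ge2$. We check that the usual monodromy argument works
in every characteristic. Let $\mathcal P$ be the space of coprime pairs of
ternary forms of degrees $d_1,d_2$, and let $\mathcal Z\to\mathcal P$ be
their universal intersection. This map is finite and flat of degree $\nu$.
It is generically \'etale, as products of general linear forms show. The
variety $\mathcal Z$ is open in a vector bundle over $\mathbb P^2$, so it
is smooth. The variety of pairs of forms with two distinct marked common
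zeros is open in a vector bundle over the space of pairs of distinct
points, so it is irreducible. Thus the Galois group of the generic fiber is
doubly transitive.

Now take for the first curve a union of $d_1$ general lines. Take for the
second a general conic tangent to one of these lines, together with
$d_2-2$ general lines. The intersection has one point of length two and
$\nu-2$ reduced points. Over the completed local ring of $\mathcal P$ at
this pair, $\mathcal Z$ splits into $\nu-2$ sections and the spectrum of a
local ring of rank two. The latter ring is regular, hence a domain. Over
the fraction field, the fiber therefore consists of $\nu-2$ rational
points and one separable point of degree two. So the Galois group contains
a transposition, and it is the full symmetric group.

It follows that the tuples $(f_1,f_2,g)$, together with an ordering of
$Z$, form an irreducible variety. Each of the finitely many dimensions in
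the definition of uniformity is constant on a dense open subset of it. For
general $(f_1,f_2,g)$, all orderings lie in all these open subsets.
\end{proof}

For $Y\subseteq Z$, let $V|_Y$ denote the image of $V$ in $k^{E\times Y}$.

\begin{lemma}\label{lem:rado}
Let $V\subseteq k^{E\times Y}$, and suppose that $\dim V|_{Y'}$ depends
only on $|Y'|$ for $Y'\subseteq Y$. Then it is a concave function of
$|Y'|$. If $\dim V\ge|Y|$, there are $\lambda_m\in k^Y$ such that
$v\mapsto\sum_m\lambda_mv_m$ maps $V$ onto $k^Y$.
\end{lemma}

\begin{proof}
For $z\in Y$, let $\Lambda_z\subseteq V^*$ be the set of functionals
$v\mapsto v_m(z)$, $m\in E$. Then $\dim V|_{Y'}$ is the rank of
$\bigcup_{z\in Y'}\Lambda_z$. Rank is submodular, which gives concavity. If
$\dim V\ge|Y|$, concavity shows that this rank is at least $|Y'|$ for every
$Y'$. By Rado's theorem~\cite{Rado}, this is the condition for the sets
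$\Lambda_z$ to have linearly independent representatives.
\end{proof}

When $|E|=1$, the increments of the concave function are $0$ or $1$. So a
uniform space $V\subseteq k^Z$ maps onto $k^Y$ whenever $|Y|\le\dim V$. In
particular, a form of degree $n$ can be prescribed at any $h(n)$ points of
$Z$. Also, every set of fewer than $h(n)$ points is the exact zero set of
an element of $\oR_n$.

\subsection{Three criteria for surjectivity}

\begin{proposition}\label{prop:criteria}
Let $W\subseteq k^{E\times Z}$ be uniform with $\dim W\ge\nu$. Let
$d_m\ge d_2$ be integers for $m\in E$, and let $d_i$ be the least of them.
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $d_i>\sigma$;
\item[(b)] $\dim\pr_iW>\nu-h(d_i)$;
\item[(c)] $\dim\pr_{i,l}W\ge\nu$ for some $l\in E\setminus\{i\}$.
\end{enumerate}
Then there are $p_m\in\oR_{d_m}$ such that $w\mapsto\sum_{m\in E}p_mw_m$
maps $W$ onto $k^Z$.
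\end{proposition}

\begin{proof}
In case (a), every $\oR_{d_m}$ equals $k^Z$, and Lemma~\ref{lem:rado}
applies. From now on assume $d_i\le\sigma$, so that $d_1\ge3$.

In case (b), split $Z=Z_1\sqcup Z_2$ with $|Z_1|=h(d_i)-1$. Choose
$\eta\in\oR_{d_i}$ with zero set $Z_1$. Since $|Z_2|\le\dim\pr_iW$, the map
$w\mapsto\eta w_i$ sends $W$ onto the functions supported on $Z_2$. Its
kernel is
\[
 K=\{w\in W:w_i=0\text{ on }Z_2\},\qquad\dim K\ge\nu-|Z_2|=|Z_1| .
\]
For $Y\subseteq Z_1$, uniformity shows that $\dim K|_Y$ depends only on
$|Y|$.

We claim that $\dim K|_{Z_1}\ge|Z_1|$. Suppose not. By concavity, the last
increment of $\dim K|_Y$ is zero. Thus, for $z\in Z_1$ and
$Y=Z_1\setminus\{z\}$, every element of $K$ that vanishes on $Y$ also
vanishes at $z$. In particular, every element of
\[
 W_0=\{w\in W:w_i=0\text{ on }Z,\ w=0\text{ on }Y\}
\]
vanishes at $z$. The conditions defining $W_0$ are invariant under the
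permutations of $Z\setminus Y$. By uniformity, $W_0$ vanishes at every
point of $Z\setminus Y$, so $W_0=0$. But $W_0$ contains the kernel of
$K\to K|_{Z_1}$. Hence $\dim K|_{Z_1}=\dim K\ge|Z_1|$ after all.

Apply Lemma~\ref{lem:rado} to $K|_{Z_1}$. Since $|Z_1|<h(d_m)$, the
resulting functions on $Z_1$ extend to elements $\lambda_m\in\oR_{d_m}$. By
Lemma~\ref{lem:perturb}, the map
$w\mapsto\eta w_i+\varepsilon\sum_m\lambda_mw_m$ is surjective for general
$\varepsilon$.

In case (c), consider the pairs $(\lambda,\mu)\in k^Z\times k^Z$ for which
$w\mapsto\lambda w_i+\mu w_l$ is surjective. They form an open set, which
is nonempty by Lemma~\ref{lem:rado}. If $(\xi p_i,\xi p_l)$ lies in this
set for some $\xi\in k^Z$, then so does $(p_i,p_l)$. It thus suffices to
show that
\[
 k^Z\times\oR_{d_i}\times\oR_{d_l}\longrightarrow k^Z\times k^Z,\qquad
 (\xi,p_i,p_l)\longmapsto(\xi p_i,\xi p_l)
\]
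is dominant. By~\eqref{eq:symmetry},
\[
 h(d_l)\ge h(d_i)\ge h(d_2)=\nu-\binom{d_1-1}2>\lceil\nu/2\rceil .
\]
Split $Z=Y\sqcup Y'$ into sets of size at most $\lceil\nu/2\rceil$. Choose
$a\in\oR_{d_i}$ with zero set $Y$ and $b\in\oR_{d_l}$ with zero set $Y'$.
The differential of our map at $(1,a,b)$ is
$(\xi,p,p')\mapsto(\xi a+p,\xi b+p')$. To reach a given pair of functions,
choose $p$ to match the first on $Y$ and $p'$ to match the second on $Y'$.
The values of $\xi$ on $Y'$ and on $Y$ then correct the first and the
second function, respectively. So the differential is surjective.
\end{proof}

\section{Counting Koszul relations}\label{sec:koszul}

Removing a common factor from several forms lowers the degrees of their
Koszul relations. The next lemma shows that, as long as the quotient is
nonzero, few of these relations are visible on $Z$.

\begin{lemma}\label{lem:koszul}
Assume $\PP(p)$. Let $\delta_3\le\cdots\le\delta_s$ be positive integers
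with $\delta_3\ge d_2-1$, and suppose that
$A(d_1,d_2,\delta_3,\ldots,\delta_s)_p\ne0$. Then the sum
\[
 \sum_{3\le a<b\le s}h(p-\delta_a-\delta_b)
\]
either has at most one nonzero term or is at most $\binom{d_1-1}2$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_3$, and $u_b=p-\delta-\delta_b+1$ for $b\ge4$. An index
$b$ with $u_b\le0$ occurs in no nonzero term, so we delete it. We may then
assume that $s\ge5$ and $u_4\ge\cdots\ge u_s\ge1$. Put $L=\sigma-\delta+1$,
so that $L\le d_1-1\le\delta$. We claim that
\begin{equation}\label{eq:usum}
 u_4+\cdots+u_s\le L-1 .
\end{equation}
This suffices. Indeed $h(p-\delta_a-\delta_b)\le N'(u_b-1)$, so the sum is
at most
\[
 \sum_{b=4}^s(b-3)\binom{u_b+1}2
 \le\sum_{b=4}^s\binom{u_b+1}2+\sum_{4\le a<b\le s}u_au_b
 =\binom{u_4+\cdots+u_s+1}2\le\binom{d_1-1}2 .
\]

Lemma~\ref{lem:consequences}(c), applied to the first five degrees, gives
$u_4+u_5\le L-1$. This proves~\eqref{eq:usum} for $s=5$ and shows that
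$L\ge3$. Assume now that $s\ge6$.

Let $H(n)=\rho(n)-\rho(n-\delta)$, so that $0\le H(n)\le\delta\nu$ and
$H(n)\le N(n)$. Put $\omega=h(\delta)-1$. For $0\le n\le L-1$,
equation~\eqref{eq:symmetry} gives
\[
 h(\delta+n)-h(n)=\nu-N'(L-1-n)-N'(n)=\omega+n(L-1-n).
\]
Therefore, for $0\le u\le L$,
\begin{equation}\label{eq:H}
 H(\delta-1+u)=\rho(\delta-1)+\omega u+\beta(u),\qquad
 \beta(u)=\sum_{n=0}^{u-1}n(L-1-n).
\end{equation}
The function $\beta$ is nondecreasing on $[0,L]$, and
$\beta(L)=\binom L3$. Also $H(\sigma)=\delta\nu-\rho(\delta-1)$
by~\eqref{eq:symmetry}. Taking $u=L$ in~\eqref{eq:H} gives
\begin{equation}\label{eq:total}
 \delta\nu=2\rho(\delta-1)+\omega L+\binom L3 .
\end{equation}

Let $D_b=\dim A(d_1,d_2,\delta_3,\ldots,\delta_b)_p$. By
Lemma~\ref{lem:consequences}(a),
\[
 D_6\le H(p)-\sum_{b=4}^6H(\delta-1+u_b)
       +\sum_{4\le a<b\le6}H(p-\delta_a-\delta_b).
\]
Substituting~\eqref{eq:H} and~\eqref{eq:total}, we obtain
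\begin{align*}
 D_6\le{}&\omega(L-u_4-u_5-u_6)+\Bigl[\binom L3-\rho(\delta-1)\Bigr]\\
 &+\bigl[N(u_5-1)+2N(u_6-1)-\beta(u_4)-\beta(u_5)-\beta(u_6)\bigr].
\end{align*}
The first bracket is at most $-L^2$, because
$\rho(\delta-1)\ge\rho(L-1)=\binom{L+2}3$. For $u=u_5$ or $u=u_6$ we have
$2u\le L-1$. Then $n(L-1-n)\ge n(n+2)\ge N'(n)$ for $1\le n<u$, and so
$\beta(u)\ge N(u-1)-1$. Since $\beta(u_4)\ge\beta(u_6)$, the second bracket
is at most $3$. Thus
\[
 0<D_6\le\omega(L-u_4-u_5-u_6).
\]
In particular $u_b\le L/3$ for $b\ge6$.

Finally let $b\ge7$ and $B=A(d_1,d_2,\delta_3,\ldots,\delta_{b-1})$. Then
$0<D_b=\dim B_p-\dim B_{p-\delta_b}$. By
Lemma~\ref{lem:consequences}(b), the Hilbert function of $B$ increases up
to degree $p-\delta_b\ge\delta$. Hence
\[
 D_{b-1}-D_b=\dim B_{p-\delta_b}\ge\dim B_{\delta-1}=\rho(\delta-1).
\]
By Lemma~\ref{lem:density}, the ratio $h(n)/N'(n)$ is nonincreasing, so
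\[
 \rho(\delta-1)\ge\frac{h(\delta)}{N'(\delta)}\,N(\delta-1)
 =\frac{\delta\,h(\delta)}3\ge\frac{L\omega}3\ge\omega u_b .
\]
It follows that $0<D_s\le\omega(L-u_4-\cdots-u_s)$, which
proves~\eqref{eq:usum}.
\end{proof}

\section{Removing a common linear factor}\label{sec:step}

\begin{proposition}\label{prop:step}
Assume $\PP(q-1)$ and $\QQ(q-1)$. Let $d_1\le\cdots\le d_r\le q$, and
suppose that
\[
 q>\sigma,\qquad F_\bd(n)>0\quad(0\le n<q),\qquad F_\bd(q)\le0 .
\]
For each $j$ with $3\le j\le r$, there are forms $f_m\in S_{d_m}$ with
$x\mid f_j$ and $(f_1,\ldots,f_r)_q=S_q$.
\end{proposition}

The proof occupies this section. Since $F_\bd(q)\le0$, we have $r\ge4$. If
$r=4$ or $d_3=1$, take for $f_1,\ldots,f_4$ powers of the four variables,
assigning $x$ to the index $\min(j,4)$, and take powers of $x$ for the
remaining forms. We may thus assume that $r\ge5$ and $d_3\ge2$.

Let $f_1,f_2$ be general, and let $g_m$ be general of degree $d_m-1$ for
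$3\le m\le r$. Below, the indices $m,a,b$ range over $\{3,\ldots,r\}$. Put
\[
 e_m=q-d_m,\qquad t_{ab}=q+1-d_a-d_b,\qquad
 \Pi=\sum_{a<b}\rho(t_{ab}-1),\qquad\kappa=\sum_{a<b}h(t_{ab}).
\]
By $\PP(q-1)$ we have $A(\bd)_{q-1}\ne0$. Lemma~\ref{lem:consequences}(c)
gives $2q+3\le d_1+\cdots+d_5\le2(d_3+d_4+d_5)-2$, so
\begin{equation}\label{eq:notriples}
 q+2<d_3+d_4+d_5 .
\end{equation}
For any type $\bc=(d_1,d_2,c_3,\ldots,c_r)$,
\begin{equation}\label{eq:expansion}
 F_\bc(n)=\sum_{T\subseteq\{3,\ldots,r\}}(-1)^{|T|}
          \rho\Bigl(n-\sum_{m\in T}c_m\Bigr).
\end{equation}
By~\eqref{eq:notriples}, the terms with $|T|\ge3$ vanish if $\bc=\bd$ and
$n=q$. They also vanish if $n\le q-1$ and all $c_m\ge d_m-1$. For
$\bd^-=(d_1,d_2,d_3-1,\ldots,d_r-1)$ we therefore get, using $h(q)=\nu$,
\begin{align}
 F_\bd(q)&=\rho(q)-\sum_m\rho(e_m)+\Pi,\label{eq:Fq}\\
 F_{\bd^-}(q-1)&=F_\bd(q)-\nu+\kappa,\label{eq:Fq1}\\
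 F_{\bd^-}(q-2)&=\rho(q-2)-\sum_m\rho(e_m-1)+\Pi.\label{eq:Fq2}
\end{align}

\subsection{The special fiber}
Let $W$ be the space of restrictions to $Z$ of the elements of
$\Syz_{q-1}(g)\subseteq\bigoplus_mR_{e_m}$.

\begin{lemma}\label{lem:special}
The forms $g_3,\ldots,g_r$ generate $R_{q-1}$, and $\dim W\ge\nu$.
\end{lemma}

\begin{proof}
If $A(\bd^-)_{q-1}\ne0$, then $F_{\bd^-}(q-1)>0$, and~\eqref{eq:Fq1} gives
$\kappa>\nu$. But either alternative of Lemma~\ref{lem:koszul} gives
$\kappa\le\nu$. This proves the first assertion, and so
\[
 \dim\Syz_{q-1}(g)=\sum_m\rho(e_m)-\rho(q-1).
\]
Since $x$ is a nonzerodivisor on $R$, the kernel of $\Syz_{q-1}(g)\to W$ is
$x\Syz_{q-2}(g)$.

Suppose that $A(\bd^-)_{q-2}\ne0$. Its dimension is then given
by~\eqref{eq:Fq2}, so $\dim\Syz_{q-2}(g)=\Pi$. By~\eqref{eq:Fq},
$\dim W=\nu-F_\bd(q)\ge\nu$.

Suppose that $A(\bd^-)_{q-2}=0$. Then $\dim W=\sum_mh(e_m)-h(q-1)$, and it
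suffices to show that $\sum_mh(e_m)\ge2\nu$. If $e_3>\sigma$, keep only the
terms with $a=3$ in $\Pi$. Since $F_\bd(q)\le0$, this gives
\[
 d_3\nu=\rho(q)-\rho(e_3)
 \le\sum_{m\ge4}\bigl(\rho(e_m)-\rho(e_m-d_3)\bigr)
 \le d_3\sum_{m\ge4}h(e_m).
\]
As $h(e_3)=\nu$, we are done. If $e_3\le\sigma$, then
$0\le e_m\le\sigma$ for all $m$. Also $e_m+2\le q-(\sigma-1)/2$, because
$d_m\ge(d_1+d_2)/2$. Hence~\eqref{eq:Fq} and~\eqref{eq:rho} give
\[
 2\nu\Bigl(q-\frac{\sigma-1}2\Bigr)=2\rho(q)\le2\sum_m\rho(e_m)
 \le\Bigl(q-\frac{\sigma-1}2\Bigr)\sum_mh(e_m).\qedhere
\]
\end{proof}

\subsection{Projections of the space of relations}
Put $E=\{3,\ldots,r\}\setminus\{j\}$ and $i=\min E$. The form $g_j$ has no
zero on $Z$, and $\sum_mg_mw_m=0$ for $w\in W$. So forgetting the
coordinate $w_j$ identifies $W$ with a subspace of $k^{E\times Z}$. This
subspace is uniform by Lemma~\ref{lem:uniform}.

\begin{lemma}\label{lem:projection}
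The space $W\subseteq k^{E\times Z}$ satisfies one of the conditions of
Proposition~\ref{prop:criteria}.
\end{lemma}

\begin{proof}
We may assume that $d_i\le\sigma$, and so $d_1\ge3$. Let $I'\subseteq R$ be
the ideal generated by $xg_i$ and by all $g_m$ with $m\ne i$. Put
$\Delta=\dim(R/I')_{q-1}$. By Lemma~\ref{lem:special}, multiplication by
$g_i$ maps $\oR_{e_i}$ onto $(R/I')_{q-1}$. Its kernel is $\pr_iW$, so
\begin{equation}\label{eq:projection}
 \dim\pr_iW=h(e_i)-\Delta .
\end{equation}
Since $q>\sigma$, we have $h(e_i)>h(\sigma-d_i)=\nu-h(d_i)$. Thus condition
(b) holds if $\Delta=0$. Assume from now on that $\Delta>0$.

\smallskip
\emph{Case 1: $q\ge\sigma+2$, or $d_m=d_2$ for some $m\ge3$ other than
$i$.}
Let $\bd'$ be obtained from $\bd^-$ by restoring the entry $d_i$. All its
entries are at least $2$. Since $d_i\ge d_2\ge d_1$, it can be ordered
increasingly so that the restored entry is not among the first two. In
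either alternative, those two entries have sum at most $q+1$. So
$\QQ(q-1)$ applies to $I'$, and $\Delta$ is the predicted dimension for
$\bd'$. Because $\Delta>0$, we get $A(\bd')_{q-1}\ne0$ and,
from~\eqref{eq:expansion},
\[
 \Delta=F_{\bd'}(q-1)=F_\bd(q)-\nu+h(e_i)+\kappa',\qquad
 \kappa'=\sum_{\substack{a<b\\a,b\ne i}}h(t_{ab}).
\]
By~\eqref{eq:projection}, $\dim\pr_iW\ge\nu-\kappa'$.

Apply Lemma~\ref{lem:koszul} to $\bd'$ with the restored entry deleted.
Either $\kappa'\le\binom{d_1-1}2=h(d_1-3)$, or $\kappa'=h(t_{ab})$ for one
pair $a,b$ not containing $i$. In the latter case $t_{ab}<d_i$
by~\eqref{eq:notriples}. Since $h$ increases strictly up to degree
$\sigma+1$, both cases give $\kappa'<h(d_i)$. So condition (b) holds.

\smallskip
\emph{Case 2: $q=\sigma+1$, and $d_m>d_2$ for all $m\ge3$ other than $i$.}
Here
\begin{equation}\label{eq:nopairs}
 d_a+d_b\ge2d_2+1\ge q+3\qquad(a<b).
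\end{equation}
For $T\subseteq\{3,\ldots,r\}$, consider
\[
 \theta_T\colon\bigoplus_{m\in T}\oR_{e_m}\longrightarrow\oR_{q-1},\qquad
 (a_m)\longmapsto\sum_{m\in T}a_mg_m .
\]
Apply $\PP(q-1)$ to $x,f_1,f_2$ and the $g_m$ with $m\in T$. In view
of~\eqref{eq:nopairs}, a nonzero cokernel of $\theta_T$ has dimension
$h(q-1)-\sum_{m\in T}h(e_m)$. So $\theta_T$ is injective or surjective.

The map $\theta_{\{j\}}$ is injective. Choose $T$ maximal subject to
$j\in T$, $i\notin T$ and the injectivity of $\theta_T$. If $T$ contains
all indices but $i$, then $\pr_i$ is injective on $W$, and condition (b)
holds. Otherwise choose $l\notin T\cup\{i\}$. Then $l\in E$, and
$\theta_{T\cup\{l\}}$ is surjective.

For $m\notin T\cup\{i,l\}$, specialize $g_m$ to $xg_m^*$, with $g_m^*$
general of degree $d_m-2$. For the other indices put $g_m^*=g_m$. By
$\PP(q-1)$ and~\eqref{eq:nopairs}, the map
\[
 \theta^*\colon\bigoplus_mR_{q-2-\deg g_m^*}\longrightarrow R_{q-2},
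 \qquad(a_m)\longmapsto\sum_ma_mg_m^*
\]
is also injective or surjective. Suppose it were surjective. Then the
specialization of $I'$ would contain $xR_{q-2}$. It also maps onto
$\oR_{q-1}$, so it would contain $R_{q-1}$. Semicontinuity would give
$\Delta=0$. Thus $\theta^*$ is injective.

Consider a relation $\sum_ma_mg_m=0$ with $a_m\in R_{e_m}$ and
$a_i,a_l\in xR$. For the specialized forms, reduction modulo $x$ and the
injectivity of $\theta_T$ show that $a_m\in xR$ for $m\in T$. Dividing the
relation by $x$ gives an element of $\ker\theta^*$. So all $a_m$ are zero.
The absence of such relations is an open condition, and it therefore holds
for general $g$. Hence $\pr_{i,l}$ is injective on $W$, and condition (c)
holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By Lemmas~\ref{lem:special} and~\ref{lem:projection} and
Proposition~\ref{prop:criteria}, there are forms $p_m$ of degree $d_m$,
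with $p_j=0$, such that $w\mapsto\sum_mp_mw_m$ maps $W$ onto $k^Z=\oR_q$.
Define $\varphi,\psi\colon\bigoplus_mR_{e_m}\to R_q$ by
\[
 \varphi(a)=\sum_ma_mxg_m,\qquad\psi(a)=\sum_ma_mp_m .
\]
The image of $\varphi$ is $xR_{q-1}$, and its kernel is $\Syz_{q-1}(g)$.
The map $\psi$ sends this kernel onto $R_q/xR_{q-1}$. By
Lemma~\ref{lem:perturb}, the forms $f_m=xg_m+\varepsilon p_m$ generate
$R_q$ for general $\varepsilon$. Moreover $f_j=xg_j$.
\end{proof}

\section{Proof of the theorems and consequences}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:factor}]
Assume $\PP(q-1)$ and $\QQ(q-1)$. We prove $\PP(q)$ and then $\QQ(q)$.
Forms of degree greater than $q$ affect neither the quotient nor the
prediction through degree $q$. So we consider only types with
$d_1\le\cdots\le d_r\le q$.

Suppose first that the predicted dimension in degree $q$ is zero. If it is
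zero already in degree $q-1$, then $A(\bd)_q=0$ by $\PP(q-1)$. Otherwise
$F_\bd$ is positive on $[0,q-1]$ and $F_\bd(q)\le0$, so $r\ge4$. For
$q\le d_1+d_2-3$ we have $F_\bd(q)=N(q)-\sum_iN(q-d_i)$, and
Proposition~\ref{prop:low} gives $A(\bd)_q=0$. For larger $q$,
Proposition~\ref{prop:step} gives the same conclusion.

Suppose next that $F_\bd$ is positive on $[0,q]$. Append $F_\bd(q)$ entries
equal to $q$. The new type has predicted dimension zero in degree $q$. By
the case just treated, $\dim A(\bd)_q\le F_\bd(q)$. The reverse inequality
follows by induction on $r$. Indeed, for $\bc=(d_1,\ldots,d_{r-1})$ we have
\[
 \dim A(\bd)_q\ge\dim A(\bc)_q-\dim A(\bc)_{q-d_r}
 \ge F_\bc(q)-F_\bc(q-d_r)=F_\bd(q).
\]
Here $A(\bc)_{q-1}\ne0$, so Lemma~\ref{lem:consequences}(a) gives the
dimension in degree $q-d_r$, and the same holds for every shorter initial
part of $\bd$. This proves $\PP(q)$.

Now let $\bd$ and $j$ be as in $\QQ(q)$. Note that $q\ge d_2$, so the first
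two forms were not discarded. If $f_j$ was discarded, then $\PP(q)$
applies. In general, semicontinuity and $\PP(q)$ show that the dimension of
the quotient is at least the predicted one. If $A(\bd)_{q-1}\ne0$, append
$\max(F_\bd(q),0)$ entries equal to $q$. Proposition~\ref{prop:step} then
gives the opposite inequality.

If $A(\bd)_{q-1}=0$, let $B$ be the quotient by the forms other than $f_j$.
We must show that $xg_j$ maps onto $B_q$, and we may assume that $B_q\ne0$.
We have $\dim B_{q-1-d_j}\ge\dim B_{q-1}$. The unimodality in
Lemma~\ref{lem:consequences}(b) gives
\[
 \dim B_{q-d_j}\ge\dim B_{q-1}\ge\dim B_q .
\]
By the same lemma, $g_j\colon B_{q-d_j}\to B_{q-1}$ and
$x\colon B_{q-1}\to B_q$ are surjective. For the second map, note that the
forms defining $B$ are general, so $x$ is a general linear form with
respect to them. This proves $\QQ(q)$ and completes the induction.
\end{proof}

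\begin{corollary}\label{cor:lefschetz}
Let $A$ be the quotient of $k[x_1,x_2,x_3,x_4]$ by general forms of any
degrees, and fix $c\ge1$. Multiplication by a general form of degree $c$
has maximal rank from $A_n$ to $A_{n+c}$ for every $n$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:consequences}(b).
\end{proof}

The passage to more variables is standard. Migliore and
Mir\'o-Roig~\cite{MM} used Anick's theorem in a similar way.

\begin{corollary}\label{cor:more}
Let $n\ge4$. Suppose that $F_\bd$ is positive on $[0,q-1]$ and that
$F_\bd(q)\ge0$. Then Fr\"oberg's conjecture holds through degree $q$ for
forms of type $\bd$ in $n$ variables.
\end{corollary}

\begin{proof}
Take general forms in the first four variables. By
Theorem~\ref{thm:main}, the Hilbert series of their quotient agrees with
$\prod_i(1-t^{d_i})/(1-t)^n$ through degree $q$, and these coefficients are
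positive for $n>4$. The generic Hilbert function is no larger, by
semicontinuity. It is lexicographically no smaller, by Fr\"oberg's
inequality~\cite{Froberg}.
\end{proof}

For $n=5$, the function $F_\bd$ is the first difference of the untruncated
prediction. So the corollary reaches the peak of the conjectured Hilbert
function.

\section{Open problems}\label{sec:open}

\subsection*{Five variables}
The degeneration~\eqref{eq:degeneration} makes sense in $n$ variables,
with $Z$ cut out by a hyperplane and the $n-2$ forms of least degree. Our
argument uses the fact that every other generator can be prescribed on
more than half of $Z$. For forms of large equal degree the corresponding
fraction is about $1/(n-2)!$. A proof for $n=5$ along these lines needs a
version of Proposition~\ref{prop:criteria} that works with one sixth of
the points.

\subsection*{Special generators}
Does Theorem~\ref{thm:factor} hold in all degrees, and with a general
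linear factor in every generator? Our proof gives no explicit generators.
In particular, it does not decide whether the five powers and one split
product of~\cite{Wang} have the predicted series for every $d$.

\end{document}
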